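\documentclass[10pt,onecolumn]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\DeclareMathOperator\E{\mathsf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\IC}{\mathrm{IC}}

\begin{document}
\allowdisplaybreaks

\title{Optimal Compression of Multiparty Protocols\\ with Independent Inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The interactive compression problem asks whether a conversation can be reproduced using a number of bits comparable to the information it reveals. We study this problem for $k$ players who hold independent inputs and communicate by broadcast. We show that the transcript of any protocol with information cost $I$ can be sampled exactly using $O(k(I+1))$ bits in expectation, however long the protocol is. The factor $k$ is optimal, even if a constant error is allowed. Earlier polynomial bounds that do not depend on the length of the protocol were restricted to two players, and the best of them was $O(I\log^2 I)$ with constant error. As applications, we show that information determines multiparty communication complexity under product distributions up to a factor $O(k)$, and we prove a direct sum theorem that is linear in the number of copies.
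\end{abstract}

\section{Introduction}

The classical source coding theorem says that a message can be described using about as many bits as its entropy. A similar statement holds for a message generated randomly from an input $X$: with common randomness, it can be sampled remotely using about as many bits as its mutual information with $X$ \cite{harsha,sfrl}. In an interactive protocol, however, each message may reveal much less than one bit, and compressing the messages separately gains nothing. Interactive compression asks for a simulation whose cost depends on the total information $I$ revealed by the transcript, rather than on the length $n$ of the protocol.

For two players, Barak, Braverman, Chen and Rao \cite{bbcr} gave a simulation using $I\cdot\mathrm{polylog}(n)$ bits, where $I$ is the information revealed to an outside observer. Braverman and Kol \cite{bk} obtained $\mathrm{poly}(I)\log\log n$. For arbitrary input distributions, no polynomial in $I$ alone suffices \cite{gkr}. (See also \cite{almost} for recent progress on compression to the information that two players reveal to each other.) Independent inputs behave differently. For these, Kol \cite{kol} removed the dependence on $n$, using $I^2\,\mathrm{polylog}(I)$ bits, and Sherstov \cite{sherstov} improved this to $O(I\log^2 I)$. All of these simulations are approximate.

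Less is known when there are more than two players. Braverman and Oshman \cite{bo} showed that in the broadcast model with $k$ players, communication can exceed information by a factor $\Omega(k/\log k)$. Kol, Oshman and Sadeh \cite{kos} gave a simulation for arbitrary input distributions using $\tilde O(kI)$ bits, together with an almost matching lower bound. The factors suppressed in their upper bound depend on $n$. To our knowledge, for $k\ge3$ it has remained open whether independence of the inputs allows any bound that is polynomial in $k$ and $I$ and free of $n$.

In this paper, we answer this question with the optimal overhead. For independent inputs, every protocol can be simulated \emph{exactly} using $O(k(I+1))$ bits in expectation, and the factor $k$ cannot be reduced. Like \cite{bbcr}, we sample from a public average of the protocol and correct the sample by rejection. Like \cite{kol,sherstov}, we use independence to locate privately known points of the transcript through their publicly known distributions. The main new difficulty is that the correction is a product of $k$ likelihood ratios. Keeping this product bounded requires each factor to stay within about $1/k$ of one, which costs further powers of $k$. We instead let the product be unbounded, and cover its upper tail with an auxiliary protocol in which every player's bias is doubled. The auxiliary protocol is needed rarely, so it can be simulated by the very compression bound we are proving. A second difficulty is that each sample is valid only up to a time that a single player knows. We repair this by letting that player resample a short part of the transcript, using the strong functional representation lemma \cite{sfrl}.

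\subsection*{Notation}

Information and relative entropy $D(\cdot\|\cdot)$ are measured in nats, communication is measured in bits, and $\log$ is base 2. The first $t$ bits of a word $w$ are denoted $w_{\le t}$. We write $s\wedge t=\min\{s,t\}$ and $z_+=\max\{z,0\}$. All constants hidden by $O(\cdot)$ are absolute.

\section{Problem Formulation}

\subsection{Broadcast Protocols and Information Cost}

There are $k\ge2$ players. Player $i$ holds $X_i$ in a finite set $\mathcal X_i$, and $X=(X_1,\ldots,X_k)$ has a product distribution $\mu$. A \emph{protocol} $\pi$ is a finite binary tree, whose nodes we identify with binary words. Each internal node $v$ has an \emph{owner} $i$, who writes the bit $a$ on a common blackboard with probability $p(a|v,x_i)$. The \emph{transcript} $M$ is the leaf that is reached, and $P_x$ is its distribution given $X=x$. The \emph{information cost} is
\[
I=I(X;M).
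\]
This definition includes private randomness. If the protocol also has public randomness $R$, its information cost is $I(X;M|R)$. Our upper bound is affine in $I$, so it extends to this case by conditioning on $R$.

\subsection{Exact Simulation}

A \emph{simulation} of $\pi$ is a broadcast protocol that may use unlimited public and private randomness and that halts almost surely. Its \emph{public history} consists of the blackboard and the public randomness used so far. The public history determines who speaks next, when to halt, and the output $\hat M$. The \emph{cost} is the expected number of bits written when $X\sim\mu$. The \emph{error} is the total variation distance between $(X,\hat M)$ and $(X,M)$. A simulation with error zero is \emph{exact}. Let $C(\pi,\mu)$ be the infimum of the costs of exact simulations. We place no restriction on computation.

\section{Main Results}

\begin{thm}\label{thm:main}
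There is an absolute constant $c_0$ such that, for every $k\ge2$, every product distribution $\mu$, and every protocol $\pi$ with information cost $I$,
\[
C(\pi,\mu)\le c_0\,k\,(I+1).
\]
\end{thm}

By Markov's inequality, stopping the simulation after $c_0k(I+1)/\varepsilon$ bits gives a worst-case bound with error at most $\varepsilon$. Theorem~\ref{thm:lower} below shows that the factor $k$ is necessary.

To prove Theorem~\ref{thm:main}, we use three tools. The first is the strong functional representation lemma of Li and El Gamal \cite{sfrl} (see also \cite{harsha}), in the form stated in \cite[Lemma 1]{remote}.

\begin{lemma}\label{lem:sfrl}
Let $(Q_z)$ be a family of distributions on a finite set, and let $Q$ have full support on that set. There exist a random variable $U$ and functions $K(z,U)\in\{1,2,\ldots\}$ and $y(K,U)$ such that, for every $z$, we have $y(K(z,U),U)\sim Q_z$ and
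\[
\E\log K(z,U)\le D(Q_z\|Q)\log e+1.6 .
\]
\end{lemma}

The Elias gamma code \cite{elias} describes $K$ using at most $2\log K+1$ bits. Hence a player who knows $z$ can publish a sample from $Q_z$ using $O(D(Q_z\|Q)+1)$ bits in expectation.

The second tool is a standard way of comparing private numbers. At any point of a simulation, the likelihood of the public history is a product of one function of each input. The inputs are therefore independent given the public history.

\begin{lemma}\label{lem:compare}
Suppose two players hold numbers, each determined by the player's input and the public history. They can announce which number is larger, or that the two are equal, without error and using at most $8$ bits in expectation given the public history.
\end{lemma}

\begin{IEEEproof}
Take a median of the current conditional distribution of the first number. Each player uses two bits to say whether her number is below, at, or above this median. This decides the comparison unless both numbers are strictly on the same side. By independence, that happens with probability at most $1/2$, and in that case they repeat.
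\end{IEEEproof}

Thus the expected cost of any adaptive sequence of comparisons is at most $8$ times the expected number of comparisons. We also use the following case of a result of Frederickson and Johnson \cite{fj}: the $k$-th smallest entry in $k$ sorted lists can be found with $O(k)$ comparisons.

The third tool lets us pass to limits.

\begin{lemma}\label{lem:compact}
If for every $\varepsilon>0$ there is a simulation with error at most $\varepsilon$ and cost at most $B+\varepsilon$, then there is an exact simulation with cost at most $B$.
\end{lemma}

\begin{IEEEproof}
For almost every value of all its randomness, a simulation is a deterministic protocol that halts on the finite support of $\mu$. Delete the branches that no input in the support reaches, and contract the nodes with one remaining child. This preserves the output, does not increase the cost, and leaves a tree with at most $|\mathrm{supp}\,\mu|$ leaves. There are finitely many such deterministic protocols. Their public mixtures form a compact set, on which error and cost are continuous.
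\end{IEEEproof}

Now fix $k$ and the alphabets, and define
\begin{equation}\label{eq:c}
c=\sup_{\pi,\mu}\frac{C(\pi,\mu)}{I+1},
\end{equation}
where the supremum is over all protocols and all product distributions on these alphabets. This number is finite, since the players can always announce their inputs. We will construct a simulation that uses \eqref{eq:c} as a subroutine and shows that $c\le O(k)+c/2$.

\subsection{Likelihood Ratios and Marks}

Set
\[
\eta=\frac1{32\sqrt k},\qquad \theta=\frac1k,\qquad \gamma=\eta\wedge\theta .
\]
Call a protocol \emph{smooth} if all its leaves have the same depth $n$, all the probabilities $p(a|v,x_i)$ are positive, and $p(a|v,x_i)\le e^{\gamma}p(a|v,x_i')$ for all $x_i,x_i'$. We assume that $\pi$ is smooth until the final step of the proof. The $t$-th bit of a word is written at \emph{time} $t$.

Let $P$ be the marginal distribution of $M$. Let $f_i(v)$ be the product of the ratios $p(a|v',x_i)/P(a|v')$ over the steps $v'\to v'a$ of $v$ that are owned by player $i$. It depends on $x$ only through $x_i$, and
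\begin{equation}\label{eq:factor}
P_x(v)=P(v)\prod_{i=1}^k f_i(v),\qquad I=\sum_{i=1}^k\E\ln f_i(M).
\end{equation}
We write $f_i(t)$ for the value of $f_i$ on the first $t$ bits of the word under discussion. One step changes $\ln f_i$ by at most $\gamma$. The inputs are independent given any prefix of $M$. Consequently, given $X_j=x_j$ and a prefix $v$, the rest of $M$ has the distribution
\begin{equation}\label{eq:hybrid}
P^j(w|v)=P(w|v)\,f_j(w)/f_j(v),
\end{equation}
under which all players other than $j$ move according to $P$.

Martingales and stopping times will always refer to the filtration generated by the word, with $x$ fixed. A stopping time may depend on all of $x$. An \emph{$i$-martingale} is a martingale that changes only at steps owned by $i$. For example, $f_i$ is an $i$-martingale whenever player $i$ moves according to $P$. A product of stopped $i$-martingales over distinct $i$ is a martingale, because only one factor changes at each step. We call this the \emph{product rule}.

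The \emph{coarse marks} of player $i$ are the successive times at which $\ln f_i$ first differs by at least $\eta$ from its value at her previous coarse mark, or at time $0$ if there is none. \emph{Fine marks} are defined in the same way with $\theta$ in place of $\eta$. A \emph{mark} is a time that is a mark of either kind. Each player can compute her own marks on any word. Different players never have a mark at the same time. For $s<t$,
\begin{equation}\label{eq:osc}
\left|\ln\frac{f_i(t)}{f_i(s)}\right|\le
\begin{cases}
3\eta&\text{if $i$ has no coarse mark in $(s,t)$,}\\
3\theta&\text{if $i$ has no fine mark in $(s,t)$.}
\end{cases}
\end{equation}

Let $N^{\mathrm c}$ be the total number of coarse marks on $M$, and let $N$ be the total number of marks. Then
\begin{equation}\label{eq:marks}
\E N^{\mathrm c}\le 3I/\eta^2=O(kI),\qquad \E N\le 3I/\eta^2+3I/\theta^2=O(k^2I).
\end{equation}
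To see this, let $z$ be the increment of $\ln f_i$ from one coarse mark (or time $0$) to the next (or time $n$). Since $1/f_i$ is a martingale under $P_x$, the conditional mean of $z$ equals that of $z+e^{-z}-1$. The latter quantity is nonnegative, and is at least $\eta^2/3$ when $|z|\ge\eta$. Summing over increments and players and using \eqref{eq:factor} gives the first bound. The argument for fine marks is the same.

\subsection{Advancing by $k$ Coarse Marks}

We first show how to make a constant amount of progress in information using $O(k)$ bits and an occasional call to \eqref{eq:c}.

\begin{lemma}\label{lem:advance}
Let $\Lambda\ge1$, and let $v$ be a publicly known word of length $t_0<n$. On words extending $v$, let $T$ be the time of the $k$-th coarse mark after $t_0$, counting all players, or $n$ if there is no such mark. The players can publish a word $w$ extending $v$ such that, given $X=x$ and the preceding public history, $w_{\le T}$ has the distribution of $P_x(\cdot|v)$ stopped at $T$. It is announced whether $T=n$. If $T<n$, the player with a mark at $T$ is identified and knows $T$. The expected cost given the preceding public history is $O(\Lambda k+c/\Lambda)$.
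\end{lemma}

\begin{IEEEproof}
\emph{The doubled protocol.} Put $\varphi_i(t)=f_i(t)/f_i(t_0)$. The coarse marks of player $i$ cut $[t_0,n]$ into \emph{segments}. Define
\[
g_i(t)=\prod_{[s,s']}\left(2\,\frac{\varphi_i(t\wedge s')}{\varphi_i(t\wedge s)}-1\right),
\]
where the product is over her first $k$ segments. By \eqref{eq:osc}, each factor lies in $[1-6\eta,1+8\eta]$. Each step changes $g_i$ by an affine function of the change in $\varphi_i$, so $g_i$ is a positive $i$-martingale under $P$. Hence
\[
G_x(w)=P(w|v)\prod_i g_i(w)
\]
is the transcript distribution of a protocol that starts at $v$.

\emph{Sampling the doubled protocol.} We claim that the players can sample $G_x$ up to some stopping time $t^*\ge T$, at expected cost $O(c+k)$ given the public history at the start of this sampling.

Let $N_i(t)$ be the number of coarse marks of $i$ in $(t_0,t]$, capped at $k$. The word is sampled in \emph{pieces}. After each piece, the players announce their counts $N_i$ in unary, and they stop if $\sum_iN_i\ge k$ or the word has length $n$. This ensures $t^*\ge T$.

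At the start of a piece, let $\nu$ be the distribution of $X$ given the initial public history, the word so far, and the announced counts. It is a product distribution. (We do not condition on the internal messages used to simulate earlier pieces.) With $X\sim\nu$ and the word continuing according to $G_X$, let
\[
\psi(u)=\sum_i\E\bigl[N_i(|u|)\,\big|\,\text{the word begins with }u\bigr].
\]
The piece is the doubled protocol, stopped at the first $u$ with $\psi(u)\ge4k$ or $|u|=n$. Initially $\psi<k$. One step changes only the owner's term in $\psi$, and by at most $k$. Thus $\E\sum_iN_i\le5k$ at the end of the piece.

The information cost of the piece is at most its expected relative entropy with respect to $P$, which is the expected increment of $\sum_i\ln g_i$. Split the increment of $\ln g_i$ at the coarse marks of $i$. At most $N_i+1$ parts contribute. Each part has the form $\ln y$, where $y$ is a ratio of two numbers in $[1-6\eta,1+8\eta]$. Since $1/g_i$ is a martingale under $G_x$, the conditional mean of $\ln y$ equals that of
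\[
\ln y+\frac1y-1\le y+\frac1y-2\le\frac{(14\eta)^2}{(1-6\eta)(1+8\eta)}\le196\eta^2 .
\]
The information cost is therefore at most $196\eta^2\cdot6k<2$. By \eqref{eq:c} and Lemma~\ref{lem:compact}, the piece can be simulated exactly at cost at most $3c$. Announcing the counts costs at most $6k$ bits in expectation.

Suppose the piece ends at $u$ with $\psi(u)\ge4k$. Given $u$, the counts are independent and lie in $[0,k]$, so their sum has variance at most $k\psi(u)$. By Chebyshev's inequality, the sum is less than $k$ with probability at most $k\psi(u)/(\psi(u)-k)^2\le4/9$. The expected number of pieces is thus at most $9/5$, which proves the claim.

\emph{One trial.} Let $Z=\Lambda+1/(2\Lambda)$. A public coin selects type 1 with probability $\Lambda/Z$, and type 2 otherwise. In type 1, the word is drawn from $P(\cdot|v)$ using public randomness, and $t^*=n$. In type 2, it is drawn from $G_x$ up to $t^*$ as above.

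Each player lists her first $k$ coarse marks in $(t_0,t^*]$, padding the list with copies of $n$. The $k$-th smallest of all these entries is $T$. Using $O(k)$ comparisons, the players identify this entry and the number $n_i$ of coarse marks of each player in $(t_0,T)$. Note that $\sum_in_i<k$. The holder of the entry announces whether $T=n$.

Let $\tau_i$ be the start of the $(n_i+1)$-th segment of player $i$, and let $T_i$ be the minimum of its end and $t^*$. She knows both times, and $\tau_i<T\le T_i$. She announces
\[
s_i=\lfloor\eta^{-1}\ln\varphi_i(\tau_i)\rfloor .
\]
Since $|s_i|\le3n_i$, these announcements take $O(k)$ bits in total. Throughout $[\tau_i,T_i]$, the value of $\varphi_i$ lies between the public numbers
\[
\alpha_i=e^{\eta(s_i-3)}\quad\text{and}\quad\beta_i=e^{\eta(s_i+4)} .
\]
For $z\in[\alpha_i,\beta_i]$, let $q_i(\cdot|z)$ be the distribution on $\{\alpha_i,\beta_i\}$ with mean $z$. It is affine in $z$. Since $\beta_i-\alpha_i\le8\eta\alpha_i$, its second moment is at most $(1+16\eta^2)z^2$. Also, for $|\ln y|\le3\eta$,
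\[
\frac{2y-1}{y^2}=1-\Bigl(1-\frac1y\Bigr)^2\ge1-16\eta^2\ge e^{-17\eta^2},
\]
so $g_i(T_i)\ge e^{-17\eta^2(n_i+1)}\varphi_i(T_i)^2$. Setting $\kappa_i=e^{-33\eta^2(n_i+1)}$, we obtain
\begin{equation}\label{eq:subprob}
\sum_r\kappa_i\,r^2\,\frac{q_i(r|\varphi_i(T_i))}{g_i(T_i)}\le1,
\qquad
\kappa:=\prod_i\kappa_i\ge e^{-66\eta^2k}\ge\frac12 .
\end{equation}

In type 1, player $i$ announces a value $r_i$ drawn from $q_i(\cdot|\varphi_i(T_i))$. In type 2, she announces $r_i=r$ with the probability given by the corresponding summand in \eqref{eq:subprob}, and with the remaining probability she rejects the trial. If nobody rejects, put $R=\prod_ir_i$. A public coin then accepts the trial with probability
\[
\frac{R\wedge\Lambda}{\Lambda}\quad\text{in type 1},\qquad
\frac{2\Lambda(R-\Lambda)_+}{\kappa R^2}\quad\text{in type 2}.
\]
The second number is at most $1$, because $(R-\Lambda)_+\le R^2/(4\Lambda)$ and $\kappa\ge1/2$. Trials are repeated until one is accepted, and the accepted word is padded to length $n$.

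\emph{Correctness and cost.} Fix $x$, the history before a trial, and a word $u$ stopped at $T$. These determine all the $n_i$ and $s_i$. Write $q(\mathbf r)=\prod_iq_i(r_i|\varphi_i(u))$. From time $T$ on, $q_i(r_i|\varphi_i)$ is an $i$-martingale under $P$, and $q_i(r_i|\varphi_i)/g_i$ is an $i$-martingale under $G_x$. Apply the product rule with the stopping times $T_i$. The probability of obtaining the prefix $u$ and the announcements $\mathbf r$ is
\[
P(u|v)\,q(\mathbf r)\quad\text{in type 1},\qquad
G_x(u)\,\frac{\kappa R^2q(\mathbf r)}{\prod_ig_i(u)}=P(u|v)\,\kappa R^2q(\mathbf r)\quad\text{in type 2}.
\]
The trial is therefore accepted with prefix $u$ with probability
\[
\frac{P(u|v)}Z\sum_{\mathbf r}q(\mathbf r)\bigl(R\wedge\Lambda+(R-\Lambda)_+\bigr)
=\frac{P(u|v)}Z\prod_i\varphi_i(u)=\frac{P_x(u|v)}Z .
\]
This is the required distribution, and each trial is accepted with probability $1/Z$. The expected numbers of trials of the two types are $\Lambda$ and $1/(2\Lambda)$, and their expected costs are $O(k)$ and $O(c+k)$.
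\end{IEEEproof}

\subsection{Returning to a Public Time}

Lemma~\ref{lem:advance} cannot be iterated directly. Only one player knows $T$, and announcing it may cost $\log n$ bits. We now extend the valid part of the word to a time that everyone knows.

Let $a_i(t)$ be the conditional probability that $i$ has a mark at time $t$, given $M_{\le t}$. Define the \emph{clock}
\[
A(t)=\sum_{s\le t}\sum_ia_i(s).
\]
It is a public function of the first $t$ bits, and $\E A(n)=\E N$. For $\xi\ge0$, let $t(\xi)$ be the first $t\ge 0$ with $A(t)\ge\xi$, or $n$ if there is none.

Put $\delta_\ell=2^{-\ell}k^{-2}$. The \emph{cells} of level $\ell\ge0$ are the intervals $[d\delta_\ell,(d+1)\delta_\ell)$ for $d=0,1,\ldots$. For a cell $J=[\xi,\xi')$, write $b_J=t(\xi)$ and $e_J=t(\xi')$. A time $t\in\{1,\ldots,n\}$ \emph{belongs} to $J$ if $b_J<t\le e_J$, or equivalently if $A(t-1)\in J$. It is \emph{interior} to $J$ if $b_J<t<e_J$. Both properties are determined by the first $t$ bits, and
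\begin{equation}\label{eq:cell}
\sum_{t\text{ interior to }J}\ \sum_ia_i(t)\le|J|.
\end{equation}

The simulation maintains a public word $w$ and a public \emph{frontier} $\xi$, initially $0$. It also maintains a \emph{pending mark} $\rho$, known to its owner $j$, and a public cell $J$ to which $\rho$ belongs.
\begin{enumerate}
\item If $t(\xi)=n$, output $w$. Otherwise \emph{advance} from $w_{\le t(\xi)}$ by Lemma~\ref{lem:advance}. If $T=n$, output $w$. Otherwise set $\rho=T$ and let $j$ be its owner. Among the maximal cells contained in $[\xi,\infty)$, let $J$ be the one to which $\rho$ belongs. Player $j$ announces its rank from the left using the gamma code.
\item Player $j$ announces whether $\rho=e_J$. If so, move $\xi$ to the right endpoint of $J$ and go to step 1.
\item Using $k-1$ comparisons, test whether another player has a mark in $(b_J,\rho)$. If so, \emph{split} $J$: player $j$ announces the half to which $\rho$ belongs, that half becomes $J$, and we go to step 2.
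\item Otherwise \emph{resample} $w$ after time $b_J$, as described below. On the new word, let $\sigma$ be the minimum of $e_J$ and the first mark after $b_J$ of a player other than $j$. If $\sigma=e_J$, move $\xi$ to the right endpoint of $J$ and go to step 1. Otherwise set $\rho=\sigma$, let $j$ be its owner, and go to step 2.
\end{enumerate}
Only finitely many splits can occur in succession. Indeed, $a_j(\rho)>0$, and by \eqref{eq:cell} the time $\rho$ cannot be interior to a cell shorter than $a_j(\rho)$.

To describe the resampling, we call advances and resamplings \emph{phases}. Let $v=w_{\le b_J}$. If the preceding phase was an advance, then $\rho$ is the $s$-th coarse mark of $j$ for some $s$, and we call her $s$-th coarse mark the \emph{designated mark}. If the preceding phase was a resampling, then $\rho$ is her first mark after $b_J$, and we call her first mark after $b_J$ the designated mark. In both cases the description applies to any word extending $v$. Among these words, define the events
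\begin{align*}
\mathcal A&=\{\text{the designated mark is interior to }J\},\\
\mathcal E&=\mathcal A\cap\{\text{the designated mark is before }\sigma\}.
\end{align*}
The current word lies in $\mathcal E$. Player $j$ knows $\mathcal A$ and the number $\omega=P^j(\mathcal A|v)>0$.

A resampling trial proceeds as follows. Using Lemma~\ref{lem:sfrl} with reference distribution $P(\cdot|v)$, player $j$ publishes a continuation up to time $e_J$, drawn from $P^j(\cdot|v)$ conditioned on $\mathcal A$. Each player $i\ne j$ computes the minimum $\sigma_i$ of $e_J$ and her first mark after $b_J$. She approves with probability
\[
e^{-3\theta}f_i(\sigma_i)/f_i(b_J),
\]
which is at most $1$ by \eqref{eq:osc}. Using $O(k)$ comparisons, the players find a holder of $\sigma=\min_{i\ne j}\sigma_i$, and test whether $\sigma=e_J$ and whether $\mathcal E$ holds. The trial succeeds if everyone approves and $\mathcal E$ holds. Trials are repeated until one succeeds, and its word is padded to length $n$.

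Let $u$ be a word stopped at $\sigma$ on which $\mathcal E$ holds. Apply the product rule to the processes $f_i$, $i\ne j$, under $P^j$. It gives
\begin{equation}\label{eq:trial}
\Pr\{\text{success with prefix }u\}=\frac{e^{-3\theta(k-1)}}{\omega}\,P_x(u|v).
\end{equation}
Thus the new word, up to $\sigma$, is drawn from $P_x$ conditioned on $\mathcal E$. The expected number of trials is at most $e^3\omega/P_x(\mathcal E|v)$.

We must check that replacing the word in this way does not bias it. For an input $x$ and a word $m$ of length $n$, the \emph{reference run} on $(x,m)$ is the run of steps 1--4 in which $w$ is held equal to $m$ throughout.

\begin{lemma}\label{lem:exact}
The simulation is exact, and its decisions in steps 1--4 are those of the reference run on its input and output. Moreover, fix $x$, a cell $J$, a player $j$, and a word $v$ stopped at $b_J$. Consider the words extending $v$ whose reference run resamples $J$ with player $j$. If there are any, they all give the same designated mark, and they form exactly the event $\mathcal E$.
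\end{lemma}

\begin{IEEEproof}
In a reference run, put $h_0=0$. Let $h_r=T$ if phase $r$ is an advance, and $h_r=\sigma$ if it is a resampling. These are strictly increasing stopping times. All decisions made before phase $r+1$ are determined by $x$ and $m_{\le h_r}$. If phase $r+1$ is an advance, it starts at time $h_r$. If it is a resampling, its pending mark is $h_r$.

Suppose phase $r+1$ on $m$ resamples $J$ with player $j$, and let $v=m_{\le b_J}$. We first show that
\[
h_{r-1}\le b_J<h_r .
\]
If phase $r$ is an advance, then $h_{r-1}=t(\xi)$ and $J\subseteq[\xi,\infty)$. If phase $r$ is a resampling, then $h_{r-1}$ is an earlier mark of a player other than $j$, and step 3 found no such mark after $b_J$. In either case the inequalities follow. Hence $x$ and $v$ determine $r$ and all decisions made before phase $r$.

They also determine the designated mark. If phase $r$ is an advance, the number of coarse marks in $(h_{r-1},b_J]$ is known from $x$ and $v$, and $j$ alone supplies the rest of the $k$ marks. If phase $r$ is a resampling, the designated mark is her first mark after $b_J$. So every extension of $v$ whose run resamples $J$ with player $j$ lies in the same event $\mathcal E$.

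Conversely, let $m'\in\mathcal E$. Its marks up to $b_J$ agree with those of $m$, and from then until the designated mark only $j$ has marks. So on $m'$ the time $h_r$ is again the designated mark. It is interior to $J$, and hence to all ancestors of $J$. Every ancestor that was split between phases $r$ and $r+1$ on $m$ contains an earlier mark of another player. That mark must be at or before $b_J$, so it is present on $m'$ as well. The same cells are therefore split on $m'$, and $J$ is resampled. This proves the second assertion, and shows that all words in $\mathcal E$ share the same earlier decisions.

We now show by induction that, given $X=x$, the prefix $w_{\le h_r}$ after phase $r$ is distributed as $M_{\le h_r}$. Runs that have ended are left unchanged. Partition the words into classes according to phase $r+1$. If it is an advance, the class consists of the extensions of $m_{\le h_r}$. If it is a resampling, the class is $\mathcal E$. The class is determined by $m_{\le h_r}$, so by induction each class is reached with its probability under $P_x$. By Lemma~\ref{lem:advance} or \eqref{eq:trial}, the phase then draws the prefix up to $h_{r+1}$ from $P_x$ conditioned on that class. This completes the induction. The new word lies in the same class, so the earlier decisions remain those of its reference run. There are at most $n$ phases, and the last one ends at time $n$.
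\end{IEEEproof}

By Lemma~\ref{lem:exact}, we may count operations in the reference run on $(X,M)$.

\begin{lemma}\label{lem:cost}
The expected number of advances is $O(I+1)$. The expected cost of everything other than the advances is $O(k(I+1))$.
\end{lemma}

\begin{IEEEproof}
\emph{Advances and splits.} Let $F$ be the number of advances and $S$ the number of splits. Every advance except the last passes $k$ new coarse marks. By \eqref{eq:marks}, $\E F\le1+\E N^{\mathrm c}/k=O(I+1)$.

No cell is split twice, and a split cell has interior marks of two different players. We count pairs of times $t<s$, interior to the same cell of level $\ell$, such that $i$ has a mark at $t$ and $j\ne i$ has a mark at $s$. Given $M_{\le s}$ and $X_i$, player $j$ has a mark at $s$ with probability $a_j(s)$. By \eqref{eq:cell}, the expected number of such pairs is at most $\delta_\ell\E N$. Hence
\[
\E S\le\sum_{\ell\ge0}\delta_\ell\E N=O(I).
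\]
Each resampling is followed by a split or by a return to step 1, so there are at most $F+S$ resamplings. Steps 2 and 3 are thus executed $O(F+S)$ times, at a total expected cost of $O(k(I+1))$.

\emph{Ranks.} We claim that every proper ancestor of a visited cell has already been split. The same holds for the proper ancestors of every maximal cell in step 1. Indeed, such an ancestor contains the frontier strictly inside it. It is therefore a proper ancestor of the visited cell whose right endpoint is the frontier. The claim follows by induction.

The cells passed over in step 1 are distinct for different advances. Each is either a half of a split cell, or a cell of level $0$ with left endpoint at most $A(n)$. The announced ranks therefore sum to at most $F+2S+1+k^2A(n)$, which has expectation $O(k^4(I+1))$. A rank $r$ costs $O(\log k+r/k^4)$ bits. So the ranks cost $O((I+1)\log k)$ bits in expectation.

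\emph{Resampling.} For each cell $J$ and player $j$, define two random variables. Let $W_{J,j}=\omega$ if some extension of $M_{\le b_J}$ has a reference run, on input $X$, that resamples $J$ with player $j$. Let $W_{J,j}=0$ otherwise. This is well defined by Lemma~\ref{lem:exact}. Let
\[
Y_{J,j}=\E\bigl[\text{number of marks of $j$ interior to }J\,\big|\,X_j,M_{\le b_J}\bigr].
\]
By \eqref{eq:hybrid} and \eqref{eq:cell},
\begin{equation}\label{eq:Y}
W_{J,j}\le Y_{J,j},\qquad\sum_j\E[Y_{J,j}\,|\,M_{\le b_J}]\le|J|.
\end{equation}

Given $x$, the class $\mathcal E$ is reached with probability $P_x(v)P_x(\mathcal E|v)$. By \eqref{eq:trial}, it contributes at most $e^3P_x(v)\,\omega$ to the expected number of trials. Each trial uses $O(k)$ comparisons and bits, in addition to the message of Lemma~\ref{lem:sfrl}. The relative entropy for that message is
\[
\ln\frac1\omega+\E^j\Bigl[\ln\frac{f_j(e_J)}{f_j(b_J)}\,\Big|\,\mathcal A\Bigr]
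\le\ln\frac1\omega+\frac{6\theta\,Y_{J,j}}\omega ,
\]
where $\E^j$ is expectation under $P^j(\cdot|v)$. Here we used \eqref{eq:osc} and the fact that $j$ has at least one interior mark on $\mathcal A$. By Wald's identity, the total expected cost of resampling is at most a constant times
\begin{equation}\label{eq:three}
\sum_{J,j}\E\Bigl[kW_{J,j}+W_{J,j}\ln\frac1{W_{J,j}}+\theta\,Y_{J,j}\one\{W_{J,j}>0\}\Bigr].
\end{equation}

First consider cells of level $\ell\ge1$. Suppose $J$ is resampled with player $j$. Its parent was split earlier, so the parent has interior marks of two different players at times at most $\rho$. One of these players is not $j$, and her mark is at or before $b_J$. Thus $W_{J,j}>0$ implies that $J$ is a right half and that a mark of another player belongs to its left sibling. Given $M_{\le b_J}$, this last event depends only on inputs other than $X_j$, so it is independent of $Y_{J,j}$. At most $N$ cells of level $\ell$ have a mark in their left sibling. By \eqref{eq:Y},
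\begin{equation}\label{eq:deep}
\sum_{J\text{ of level }\ell}\ \sum_j\E\bigl[Y_{J,j}\one\{W_{J,j}>0\}\bigr]\le\delta_\ell\E N=O(2^{-\ell}I).
\end{equation}
Also, at most $kN$ pairs $(J,j)$ of level $\ell$ have $W_{J,j}>0$.

Next consider level $0$. Here $\sum_{J,j}\E Y_{J,j}\le\E N$, and at most $k(1+k^2A(n))$ pairs have $W_{J,j}>0$. Write
\[
\omega=P^j(\mathcal E|v)+P^j(\mathcal A\setminus\mathcal E|v).
\]
By \eqref{eq:osc}, every word $u$ stopped at $\sigma$ satisfies $P^j(u|v)\le e^3P_x(u|v)$. The first term is therefore at most $e^3P_x(\mathcal E|v)$. Summed over $J,j$ and averaged, it contributes at most $e^3\E(F+S)$.

On $\mathcal A\setminus\mathcal E$, another player has an interior mark at $\sigma$, and $j$ has an interior mark after $\sigma$. Let $Y_j(t)$ be the expected number of marks of $j$ that are after $t$ and interior to the level-$0$ cell of $t$, given $X_j$ and $M_{\le t}$. Condition on the word up to $\sigma$, and use \eqref{eq:hybrid} and the same change of measure. The total contribution of the second term is then at most
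\[
e^3\sum_{t}\sum_j\E\bigl[\one\{\text{a player other than $j$ has a mark at }t\}\,Y_j(t)\bigr]\le e^3\delta_0\E N .
\]
The inequality holds because the two factors are independent given $M_{\le t}$, and $\sum_j\E[Y_j(t)|M_{\le t}]\le\delta_0$ by \eqref{eq:cell}. Combining the two levels of analysis and using $W_{J,j}\le Y_{J,j}$ in \eqref{eq:deep}, we obtain
\begin{equation}\label{eq:W}
\sum_{J\text{ of level }\ell}\ \sum_j\E W_{J,j}=O(2^{-\ell}(I+1))\qquad\text{for all }\ell\ge0 .
\end{equation}

The first term in \eqref{eq:three} is $O(k(I+1))$ by \eqref{eq:W}. The third is $O(\theta\E N)=O(kI)$. For the second, use
\[
W\ln(1/W)\le LW+e^{-L}\one\{W>0\}
\]
with $L=\ell+5\ln k$ at level $\ell$. At each level, the expected number of pairs with $W_{J,j}>0$ is $O(k^5(I+1))$. Together with \eqref{eq:W}, this bounds the second term by $O((I+1)\log k)$.
\end{IEEEproof}

\subsection{The Optimal Overhead}

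We can now remove the smoothness assumption and solve for $c$.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:advance}--\ref{lem:cost}, there is an absolute constant $K\ge1$ such that, for every $\Lambda\ge1$, every smooth protocol satisfies
\begin{equation}\label{eq:boot}
C(\pi,\mu)\le K\,(\Lambda k+c/\Lambda)\,(I+1).
\end{equation}

Now let $\pi$ be arbitrary, padded so that all leaves have the same depth. We smooth it as in \cite{bbcr}. For odd $r$, define $\pi_r$ as follows. The owner draws each bit of $\pi$ privately and writes $r$ independent noisy copies of it. The players then continue as if the majority of these copies had been written. Each copy is correct with probability $1/2+\beta$, where $\beta>0$ is fixed so that $(1+2\beta)/(1-2\beta)\le e^\gamma$. Then $\pi_r$ is smooth.

Let $B$ be the sequence of privately drawn bits and $\hat B$ the sequence of majorities. The transcript of $\pi_r$ is independent of $X$ given $(B,\hat B)$. As $r\to\infty$, the distribution of $(X,B,\hat B)$ converges, on a fixed finite set, to that of $(X,M,M)$. So the information cost of $\pi_r$ is at most $I(X;B,\hat B)=I+o(1)$. Simulating $\pi_r$ exactly and outputting the majorities simulates $\pi$ with error $o(1)$. By Lemma~\ref{lem:compact}, \eqref{eq:boot} holds for $\pi$ as well.

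Take $\Lambda=2K$ and then the supremum in \eqref{eq:c}. This gives $c\le2K^2k+c/2$. Since $c$ is finite, $c\le4K^2k$. This bound does not depend on the alphabets.
\end{IEEEproof}

We next show that the factor $k$ is needed. The example is a noisy version of the rare-input construction behind the gap in \cite{bo}.

\begin{thm}\label{thm:lower}
For every $k\ge2$, there are a product distribution and a protocol with $I<1$ such that every simulation with error at most $1/16$ has cost at least $k/16$. Consequently, the supremum of $C(\pi,\mu)/(I+1)$ over all $k$-player protocols and product distributions is $\Theta(k)$.
\end{thm}

\begin{IEEEproof}
Let the $X_i$ be independent $\mathrm{Bern}(1/k)$ variables. Each player writes her bit, flipped with probability $1/4$. Then
\[
I\le\E D(P_X\|P_{\mathbf 0})=D\bigl(\mathrm{Bern}(3/4)\,\|\,\mathrm{Bern}(1/4)\bigr)=\tfrac12\ln3<1 .
\]
Let $\mathbf e_i$ be the input with a single one in position $i$. We have $\mu(\mathbf 0)\ge1/4$ and $\mu(\mathbf e_i)\ge1/(4k)$. The total variation distance between $P_{\mathbf 0}$ and $P_{\mathbf e_i}$ is $1/2$.

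Consider a simulation with error $\varepsilon$. Let $d(x)$ be the total variation distance between its output on $x$ and $P_x$. Then $k\,d(\mathbf 0)+\sum_id(\mathbf e_i)\le4k\varepsilon$. Run the simulation on $\mathbf 0$ and on $\mathbf e_i$ with the same randomness. The outputs agree unless player $i$ speaks in the run on $\mathbf 0$. She therefore speaks in that run with probability at least $1/2-d(\mathbf 0)-d(\mathbf e_i)$. Summing over $i$, the cost is at least $\frac14(k/2-4k\varepsilon)=k(1/8-\varepsilon)$.
\end{IEEEproof}

\begin{rem}
Theorem~\ref{thm:lower} determines the best factor in Theorem~\ref{thm:main} using a protocol with bounded $I$. We do not claim a matching lower bound $\Omega(kI)$ for every pair $(k,I)$.
\end{rem}

\section{Applications}

\subsection{Communication Complexity under Product Distributions}

Let $\Phi$ be a relation between inputs and a finite set of answers. Consider public-coin protocols whose answer is determined by the public history and is wrong with probability at most $\varepsilon$ under $\mu$. Let $\CC_\varepsilon(\Phi,\mu)$ be the infimum of their expected communication, and $\IC_\varepsilon(\Phi,\mu)$ the infimum of their information cost over protocols of finite length. Since our simulation is exact, these can be compared at the same error, including $\varepsilon=0$.

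\begin{prop}\label{prop:cc}
For every product distribution $\mu$ and every $\varepsilon\ge0$,
\[
\IC_\varepsilon(\Phi,\mu)\le\CC_\varepsilon(\Phi,\mu)\le c_0k\bigl(\IC_\varepsilon(\Phi,\mu)+1\bigr).
\]
\end{prop}

\begin{IEEEproof}
As in the proof of Lemma~\ref{lem:compact}, any protocol can be replaced by a finite public mixture of finite trees, without changing its error or increasing its expected communication. Given the public randomness $R$, the transcripts form a prefix-free set. Hence $I(X;M|R)\le H(M|R)\le\E|M|$, which gives the first inequality. The second is Theorem~\ref{thm:main}.
\end{IEEEproof}

\subsection{Multiparty Direct Sum}

Suppose the players receive $q$ independent instances of $\Phi$, each distributed according to $\mu$. Let $\CC^{(q)}_\varepsilon(\Phi,\mu)$ be the least expected communication needed to answer all of them, with the error probability averaged over the instances at most $\varepsilon$. The standard embedding argument \cite{cswy,bbcr} now gives a bound with no logarithmic loss in $q$ or in the communication.

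\begin{prop}\label{prop:sum}
For every product distribution $\mu$, every $\varepsilon\ge0$, and every $q\ge1$,
\[
\CC^{(q)}_\varepsilon(\Phi,\mu)\ge q\left(\frac{\CC_\varepsilon(\Phi,\mu)}{c_0k}-1\right).
\]
\end{prop}

\begin{IEEEproof}
Take a finite protocol for $q$ instances, with expected communication $B$ and public randomness $R$. To solve one instance, the players place it at a public uniformly random position. They sample the other instances privately, which is possible because $\mu$ is a product. The resulting protocol has error at most $\varepsilon$. Since the instances $X^{(1)},\ldots,X^{(q)}$ are independent, its information cost is
\[
\frac1q\sum_{s=1}^qI(X^{(s)};M|R)\le\frac1q\,I(X^{(1)},\ldots,X^{(q)};M|R)\le\frac Bq .
\]
Proposition~\ref{prop:cc} gives $\CC_\varepsilon(\Phi,\mu)\le c_0k(B/q+1)$.
\end{IEEEproof}

The dependence on $k$ here is optimal up to a logarithmic factor, in line with \cite{bo}. Let $\Phi$ be the OR of $k$ independent $\mathrm{Bern}(1/k)$ bits. The argument of Theorem~\ref{thm:lower} shows that one instance needs at least $k(1/4-\varepsilon)$ bits. On the other hand, $q$ instances can be solved without error using at most $k+q\log(ek)$ bits in expectation, by letting each player send a Huffman codeword for her $q$ bits.

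\end{document}
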